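\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sfE}{\mathsf E}\newcommand{\sfK}{\mathsf K}\newcommand{\sfF}{\mathsf F}
\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}
\newcommand{\fb}{\mathfrak b}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\DC}{DC}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Critical regularity for almost periodic NLS solutions]{The Critical Sobolev Regularity for Almost Periodic Solutions of the Cubic Defocusing NLS}
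\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the regularity at which Deift's conjecture becomes true for the cubic defocusing nonlinear Schr\"odinger equation with small quasiperiodic data. If the frequency is Diophantine with exponent $\tau$, every datum that is small in $H^{2\tau}(\bbT^d)$ has a unique global solution, almost periodic in space and time. Below twice the optimal Diophantine exponent, there are arbitrarily small real analytic data whose solution is not almost periodic. For badly approximable frequencies the conjecture holds for small data in $H^s$ exactly when $s\ge 2d-2$. For almost every frequency it holds exactly when $s>2d-2$.

The positive result rests on a KAM scheme that loses no regularity. The negative one rests on an exact embedding of the critical almost Mathieu operator into a narrow band of a Lam\'e operator.
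\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is the long time behavior of solutions of
\begin{equation}\label{nls}
iu_t=-\partial_x^2u+2|u|^2u,\qquad u(x,0)=\varphi(x).
\end{equation}
Deift \cite{Deift} asked whether almost periodic initial data for the KdV equation lead to solutions that are almost periodic in time. For small analytic quasiperiodic data with Diophantine frequency, the answer is yes by Damanik--Goldstein \cite{DG} and Binder--Damanik--Goldstein--Luki\'c \cite{BDGL}; see also \cite{EVY}. Fillman--Li--Luki\'c--Zhou \cite{FLLZ} proved the corresponding theorem for \eqref{nls}. Zhang \cite{Z1} then weakened the hypotheses in its inverse spectral part.

In general the answer is no. Chapouto--Killip--Vi\c{s}an \cite{CKV} gave a rough counterexample for KdV, and Zhang \cite{Z2} gave a smooth limit-periodic one for \eqref{nls}. Global existence is not the obstacle: for sufficiently regular bounded data it was proved by Kotani--Wang--Xu--Zhang \cite{KWXZ} and Klaus \cite{Klaus}. We ask how far the analyticity assumption of \cite[Theorem 1.1]{FLLZ} can be relaxed.

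\subsection{Small quasiperiodic initial data}
Let $d\ge2$, $\bbT^d=\bbR^d/2\pi\bbZ^d$, and
\begin{equation}\label{data}
\varphi(x)=\widetilde\varphi(\omega x),\qquad \widetilde\varphi:\bbT^d\to\bbC .
\end{equation}
We write $\omega\in\DC(\kappa,\tau)$ if $|\langle k,\omega\rangle|\ge\kappa|k|^{-\tau}$ for all $k\in\bbZ^d\setminus\{0\}$, where $|k|=\sum|k_i|$. This is weaker than the Diophantine condition of \cite{FLLZ}. Dirichlet's theorem forces $\tau\ge d-1$, and $\omega$ is \emph{badly approximable} if $\tau=d-1$ is possible. Solutions are understood in the sense of distributions, and almost periodicity in the sense of Bohr.

\begin{theorem}\label{thm:yes}
Let $\omega\in\DC(\kappa,\tau)$. There is $\epsilon_0=\epsilon_0(d,\kappa,\tau)>0$ such that, if
\[
\|\widetilde\varphi\|_{H^{2\tau}(\bbT^d)}<\epsilon_0,
\]
then \eqref{nls}, \eqref{data} has a global solution $u(x,t)=\widetilde u(\omega x,t)$, with $\widetilde u\in C(\bbR,H^{2\tau})$, that is almost periodic on $\bbR^2$. More precisely, $u(x,t)=\mathcal M(\zeta+x\nu+t\nu')$ for a continuous function $\mathcal M$ on a torus of at most countable dimension. Every solution $v$ on $\bbR\times[0,T]$ with the same datum and with
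\begin{equation}\label{class}
\sup_{x\in\bbR,\ 0\le t\le T}\big(|v(x,t)|+\|\partial_xv(\cdot,t)\|_{L^2(x,x+1)}\big)<\infty
\end{equation}
equals $u$.
\end{theorem}

For $d\ge2$ this contains \cite[Theorem 1.1]{FLLZ}. For the golden mean it requires two derivatives in $L^2(\bbT^2)$. The exponent $2\tau$ cannot be lowered.

\begin{theorem}\label{thm:no}
Let $\omega$ be Diophantine, and let $s\ge0$ satisfy
\begin{equation}\label{liminf}
\liminf_{|k|\to\infty}|k|^{s/2}\log|k|\,|\langle k,\omega\rangle|=0 .
\end{equation}
Then there are real analytic $\widetilde\varphi:\bbT^d\to\bbR$, of arbitrarily small $H^s$ norm, for which \eqref{nls}, \eqref{data} has no solution that is almost periodic on $\bbR^2$.
\end{theorem}

In particular, the smallness assumption in \cite[Theorem 1.1]{FLLZ} cannot be dropped at any Diophantine frequency. Say that $(\omega,s)$ has the \emph{Deift property} if all sufficiently small $\widetilde\varphi\in H^s(\bbT^d)$ give almost periodic solutions.

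\begin{coro}\label{cor}
Let $\omega$ be Diophantine and $\tau(\omega)=\inf\{\tau:\omega\in\DC(\kappa,\tau)\text{ for some }\kappa>0\}$.
\begin{enumerate}
\item[(a)] The Deift property holds for $s>2\tau(\omega)$ and fails for $s<2\tau(\omega)$.
\item[(b)] If $\omega$ is badly approximable, it holds if and only if $s\ge2d-2$.
\item[(c)] For Lebesgue almost every $\omega$, it holds if and only if $s>2d-2$.
\end{enumerate}
\end{coro}

\subsection{Inverse spectral theory}
The Lax operator of \eqref{nls} is the Dirac operator
\[
\Lambda_\varphi=i\sigma_3\frac{d}{dx}+\begin{bmatrix}0&\varphi\\ \overline\varphi&0\end{bmatrix},\qquad\sigma_3=\diag(1,-1).
\]
We denote its spectrum by $\Sigma$ and its Lyapunov exponent by $\gamma$. The \emph{height} of a gap is the maximum of $\gamma$ on it. A closed set $\sfE$ is \emph{homogeneous} if $|\sfE\cap(\lambda-r,\lambda+r)|\ge cr$ for all $\lambda\in\sfE$ and $r>0$.

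The results of \cite{FLLZ,Z1} require at least a second moment of the gap lengths. This makes $\varphi$ twice continuously differentiable, so they do not cover Theorem~\ref{thm:yes}. In Proposition~\ref{prop:inv} we use summability of the heights instead. The proof follows the finite gap approximation of Sodin--Yuditskii \cite{SY95}, with the rotation flow and the extra Abel coordinate of \cite{BLY2,FLLZ}.

\subsection{Direct spectral theory and almost reducibility}
Let $\rho$ be the rotation number and $\xi_k=\frac12\langle k,\omega\rangle$. Let $G_k$ be the gap on which $\rho=\xi_k$, if there is one, and let $h_k$ be its height.

\begin{theorem}\label{thm:spec}
Under the assumptions of Theorem~\ref{thm:yes}, $\gamma$ vanishes on $\Sigma$, $\rho$ is $\frac12$-H\"older continuous, and
\[
h_k\le C(1+|k|)^{-\tau},\qquad \sum_kh_k<\infty .
\]
The spectrum is homogeneous and purely absolutely continuous.
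\end{theorem}

The proof is a KAM scheme with removal of resonances, as introduced by Eliasson \cite{El}. Finitely differentiable versions and their spectral consequences are in \cite{Ch,CCYZ,Cai,CW}; these need many more than $2\tau$ derivatives. We estimate small divisors collectively, as R\"ussmann did \cite{Ru}.

At the exponent $2\tau$ the corrections are only square summable, and the conjugacies need not obey the natural bound in $L^\infty$. We bound them in $L^8$ by a martingale-type argument. Square summability plays a similar role in work of Herman \cite{He} and Katznelson--Ornstein \cite{KO}.

\subsection{Further discussion}
For Theorem~\ref{thm:no} we construct data whose spectrum has an isolated piece of measure zero. You--Zhou \cite{YZ} embed a single cocycle into a quasiperiodic flow. We need to embed the whole family of critical almost Mathieu cocycles, analytically in the energy. Such a piece of spectrum is incompatible with almost periodicity when the time frequencies of its gaps are rationally independent. Rational independence is also used in the counterexamples of \cite{VY,Z2} and in the program of \cite{DLVY}.

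Two cases are not settled here. We do not treat non-Diophantine frequencies. At the single exponent $s=2\tau(\omega)$, we do not decide the Deift property for those $\omega$ that satisfy neither $\DC(\kappa,s/2)$ nor \eqref{liminf}; they form a null set.

\subsection{Outline of the paper}
Section~\ref{sec:bg} collects background. Sections~\ref{sec:inv} and \ref{sec:kam} contain the inverse and the direct spectral theory. Section~\ref{sec:emb} constructs the embedding, and Section~\ref{sec:obs} derives the obstruction to almost periodicity. The main results are deduced in Section~\ref{sec:main}.

\section{Background}\label{sec:bg}

\subsection{Almost periodic functions}
We write $\Av$ for the Bohr mean. By a theorem of Bohr, a unimodular almost periodic function on $\bbR$ has the form $e^{i(ct+P(t))}$ with $P$ real and almost periodic.

\begin{lemma}\label{lem:dense}
If $\nu\in\bbR^m$ has rationally independent entries and $P:\bbR\to\bbR^m$ is almost periodic, then $t\mapsto t\nu+P(t)$ has dense range in $\bbT^m$.
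\end{lemma}

\begin{proof}
By uniform approximation we may assume that $P$ is a trigonometric polynomial. The curve is then the restriction of a map $\chi+\widetilde P$ to a dense line in some $\bbT^D$. Here $\chi:\bbT^D\to\bbT^m$ is a surjective homomorphism and $\widetilde P:\bbT^D\to\bbR^m$ is continuous. The lift of $\chi+\widetilde P$ is a bounded perturbation of a linear surjection, so it is onto by Brouwer's theorem.
\end{proof}

\subsection{The Cauchy problem}
Let $\partial_\omega=\langle\omega,\nabla\rangle$ and $s>d/2$. The group $e^{it\partial_\omega^2}$ is unitary on $H^s(\bbT^d)$, and $\||f|^2f\|_{H^s}\le C\|f\|_\infty^2\|f\|_{H^s}$. Hence $i\widetilde u_t=-\partial_\omega^2\widetilde u+2|\widetilde u|^2\widetilde u$ has a local solution in $H^s$, which continues for as long as it stays bounded in $L^\infty$.

\begin{lemma}\label{lem:uniq}
\begin{enumerate}
\item[(a)] Suppose that $\widetilde\varphi\in H^s$, $s>d/2$, and that $u$ is a solution of \eqref{nls}, \eqref{data} which is almost periodic on $\bbR^2$. Then $\widetilde u\in C(\bbR,H^s)$ is global and $u(x,t)=\widetilde u(\omega x,t)$.
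\item[(b)] Two solutions that satisfy \eqref{class} and have the same datum coincide.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w=u-\widetilde u(\omega\,\cdot,\cdot)$. Duhamel's formula for the Bohr--Fourier coefficients in $x$ and Parseval's identity give, on compact intervals of existence,
\[
(\Av|w(\cdot,t)|^2)^{1/2}\le C\Big|\int_0^t(\Av|w(\cdot,t')|^2)^{1/2}dt'\Big| .
\]
So $w=0$. Thus $\widetilde u$ is bounded, and hence global.

(b) Let $w$ be the difference of the solutions and $I(t)=\int e^{-|x|/r}|w|^2dx$, $r\ge1$. Then
\[
I'\le CI+r^{-2}\int e^{-|x|/r}|w_x|^2dx\le CI+C/r .
\]
Apply Gronwall's inequality and let $r\to\infty$.
\end{proof}

\subsection{Dirac operators}
The equation $\Lambda_\varphi\psi=z\psi$ reads
\begin{equation}\label{sys}
\psi'=(-iz\sigma_3+Q)\psi,\qquad Q=\begin{bmatrix}0&i\varphi\\-i\overline\varphi&0\end{bmatrix}\in\mathrm{su}(1,1).
\end{equation}
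Let $\varphi$ be bounded. For $z$ in $\bbC_+$ or in a gap, let $\psi^\pm$ be the solutions that decay at $\pm\infty$. Evaluating at the origin, put
\[
s_+=\frac{\psi_1^+}{\psi_2^+},\qquad s_-=\frac{\psi^-_2}{\psi^-_1},\qquad m_\pm=i\frac{1+s_\pm}{1-s_\pm},\qquad R=\frac{-2}{m_++m_-}=i\frac{(1-s_+)(1-s_-)}{1-s_+s_-}.
\]
We use the following standard facts; see \cite{CG,FLLZ}. We have $|s_\pm|<1$ in $\bbC_+$, $|s_\pm|=1$ on gaps, and $s_\pm(iy)\to0$ as $y\to\infty$. The functions $m_\pm$ and $R$ are Herglotz. On each gap $R$ is real, analytic and strictly increasing, and it vanishes exactly where $s_+=1$ or $s_-=1$. The pair $s_\pm$ determines $\varphi$, and in $\bbC_+$ it depends continuously on $\varphi$ under bounded weak-$*$ convergence. Replacing $\varphi$ by $e^{i\beta}\varphi$ multiplies $s_\pm$ by $e^{\pm i\beta}$.

For continuous quasiperiodic $\varphi$ we also use the following \cite{JM,Jo,DJ}. The function
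\[
\Theta(z)=z-\Av(\overline\varphi s_+)
\]
is analytic in $\bbC_+$ and across the gaps, and $|\Theta(z)-z|\le\|\varphi\|_\infty$. Its imaginary part is $\gamma$, and its real part on $\bbR$ is $\rho$. The function $\rho$ is continuous and nondecreasing, and its intervals of constancy are the closures of the gaps. The function $\gamma$ is subharmonic, symmetric under conjugation, and harmonic off $\Sigma$. For $y>0$, $\gamma(\lambda+iy)$ increases with $y$ and equals $y+(P_y*\gamma)(\lambda)$, where $P_y$ is the Poisson kernel. Finally, $\lambda\notin\Sigma$ if and only if \eqref{sys} is uniformly hyperbolic.

If $\gamma=0$ on $\Sigma$, then $\gamma$ is continuous by upper semicontinuity. Comparison with a one-gap set gives $\gamma(\lambda)\ge\sqrt{(\lambda-a)(b-\lambda)}$ on a gap $(a,b)$. So the length of a gap is at most twice its height.

\section{Inverse Spectral Theory of Reflectionless Operators}\label{sec:inv}

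In this section we enumerate the gaps as $G_j=(a_j,b_j)$, $j\ge0$, with heights $h_j$.

\begin{prop}\label{prop:inv}
Let $\varphi$ be continuous and quasiperiodic. Assume that $\Sigma$ is homogeneous, that $\gamma=0$ on $\Sigma$, and that $\sum h_j<\infty$ and $\int|\lambda|\gamma(\lambda)\,d\lambda<\infty$. Then $\Lambda_\varphi$ has purely absolutely continuous spectrum, and \eqref{nls} has a solution $u(x,t)=\mathcal M(\zeta+x\nu+t\nu')$ with $\mathcal M$ continuous on a torus of at most countable dimension.
\end{prop}

A potential is \emph{reflectionless} on $\sfE$ if $s_-=\overline{s_+}$ almost everywhere on $\sfE$. Let $\cR(\sfE)$ be the set of bounded potentials that have spectrum $\sfE$ and are reflectionless on it. Let $\mathcal D(\sfE)$ be the product of the circles $\{(\mu_j,\epsilon_j)\}$, where $\mu_j\in[a_j,b_j]$, $\epsilon_j=\pm$, and the two signs are identified at the endpoints. We use four known results.
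\begin{enumerate}
\item[(i)] The reflectionless property on a fixed set persists under locally uniform convergence of $s_\pm$ in $\bbC_+$ \cite{Rem,BLY1}.
\item[(ii)] An ergodic Dirac operator is almost surely reflectionless on $\{\gamma=0\}$. This is Kotani's theorem \cite{Ko}; see \cite{DJ,SSB} for Dirac operators.
\item[(iii)] If $\sfE$ is homogeneous and a Herglotz function has purely imaginary boundary values almost everywhere on $\sfE$, then its measure has no singular part on $\sfE$ \cite{PR}.
\item[(iv)] Let $\sfE$ be compact and homogeneous. For a bounded gap $G_k$, let $w_k$ be the harmonic measure in $\widehat\bbC\setminus\sfE$ of the part of $\sfE$ to the right of $G_k$. Then the Abel map with components
\begin{equation}\label{abel}
\cA_k(D)=\frac12\sum_j\epsilon_j\big(w_k(\mu_j)-w_k(a_j)\big)\pmod1
\end{equation}
is a homeomorphism from $\mathcal D(\sfE)$ onto the product of circles indexed by the bounded gaps \cite{SY97}.
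\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
Put $\sfE=\Sigma$. By (i) and (ii), $\varphi\in\cR(\sfE)$. The maximal spectral measure is the measure of $i(1+s_+s_-)/(1-s_+s_-)$, so it is absolutely continuous by (iii). We assume that there are infinitely many gaps, since the other case is classical. Note that $\sum|G_j|\le2\sum h_j<\infty$.

\emph{Step 1: divisors.} For a potential in $\cR(\sfE)$, the exponential Herglotz representation gives
\begin{equation}\label{prod}
R(z)=i\prod_j\frac{z-\mu_j}{\sqrt{(z-a_j)(z-b_j)}},\qquad\mu_j\in[a_j,b_j].
\end{equation}
If $\mu_j\in G_j$, define $\epsilon_j$ by $s_{\epsilon_j}(\mu_j)=1$. This gives a divisor $D\in\mathcal D(\sfE)$.

The divisor determines the potential. Indeed, by (iii), the measure of $m_++m_-=-2/R$ consists of an absolutely continuous part and of point masses at the $\mu_j\in G_j$. The first is shared equally by $m_\pm$. The point masses are assigned by the $\epsilon_j$. The constants are fixed by $m_\pm(iy)\to i$.

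Let $\sfE_n=\bbR\setminus\bigcup_{j<n}G_j$. We recall from \cite[Chapter 3]{GH} that $\cR(\sfE_n)$ is in bijection with $\mathcal D(\sfE_n)$ and is preserved by the flow of \eqref{nls}, and that on it
\begin{equation}\label{trace}
\Re\varphi(0)=-\frac12\sum_{j<n}(a_j+b_j-2\mu_j).
\end{equation}
Applying \eqref{trace} to rotations and translates shows that these potentials are bounded by $\frac12\sum|G_j|$.

Suppose that $D_n\in\mathcal D(\sfE_n)$ converge entrywise to $D$. Any weak-$*$ limit point of the corresponding potentials is reflectionless on $\sfE$ by (i), and its function $R$ is \eqref{prod}. For each $j$, one of $m_\pm$ has no pole in $G_j$, and this passes to the limit. So the limit point lies in $\cR(\sfE)$ and has divisor $D$. Thus every divisor comes from a unique potential. By compactness, convergence of the $D_n$ is equivalent to weak-$*$ convergence of the potentials.

\emph{Step 2: finite gap flows.} Let $w_k$ and $w_k^n$ be the harmonic measures of the part of the boundary to the right of $G_k$, in $\bbC\setminus\sfE$ and $\bbC\setminus\sfE_n$ respectively. Define $\cA_k$ and $\cA^n_k$ by \eqref{abel}, now including $k=0$.

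Number the rotation, translation and NLS flows by $m=0,1,2$. On $\cR(\sfE_n)$ they obey Dubrovin's equations \cite{GH,FLLZ}
\[
\dot\mu_j=c_m\epsilon_j\,q_m(\mu_j)/R'(\mu_j),
\]
where the $c_m$ are absolute constants and $q_m$ is the polynomial part of $-iz^mR(z)$. The function $\partial_zw_k^n/R$ is rational, with poles at most at the $\mu_j$. By the residue theorem, the derivative of $\cA_k^n$ along the $m$th flow is an absolute constant times the coefficient of $z^{-m-1}$ in $\partial_zw^n_k$ at infinity.

Fix $c\in G_k$ and put $f_n=w^n_k-1_{(c,\infty)}$ on $\bbR$. The Poisson formula gives
\[
2\pi i\,\partial_zw_k^n=\frac1{c-z}+\int\frac{f_n(\lambda)\,d\lambda}{(\lambda-z)^2},\qquad z\in\bbC_+ .
\]
Apart from the factor $2\pi i$, the three coefficients are $-1$, $-c+\int f_n$ and $-c^2+2\int\lambda f_n$. Hence, if $u_n$ is a solution in $\cR(\sfE_n)$ and $D_n(\beta,x,t)$ is the divisor of $e^{i\beta}u_n(\cdot+x,t)$, then
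\begin{equation}\label{lin}
\cA^n_k(D_n(\beta,x,t))=\cA_k^n(D_n(0,0,0))-\frac\beta{2\pi}+x\nu_{k,n}+t\nu'_{k,n}.
\end{equation}
The constant multiplying $\beta$ is read off from the constant potentials.

\emph{Step 3: the limit.} On the line $\Re z=c$, $\gamma$ has a positive lower bound. The maximum principle on each side of this line gives
\[
|w_k^n(z)-1_{\{\Re z>c\}}|\le C_k\gamma(z),
\]
uniformly in $n$. It follows that $w_k^n\to w_k$ locally uniformly in $\bbC$, and that the terms of \eqref{abel} with $j\neq k$ are bounded by $C_kh_j$. Therefore $\cA$ is continuous, and $\cA_k^n(D_n)\to\cA_k(D)$ whenever $D_n\to D$. By dominated convergence, $\nu_{k,n}$ and $\nu'_{k,n}$ have limits $\nu_k$ and $\nu'_k$. By Step 1, rotation by $\beta$ subtracts $\beta/2\pi$ from every $\cA_k$ on $\cR(\sfE)$ as well.

We claim that $\cA$ is a homeomorphism onto the torus. Send a point of $G_0$ to infinity by a M\"obius map and apply (iv). This shows that, for a fixed entry $(\mu_0,\epsilon_0)$, the differences $(\cA_k-\cA_0)_{k\ge1}$ parametrize the remaining entries bijectively. Together with rotations, this gives surjectivity. Now suppose $\cA(D)=\cA(D')$. Rotate the two potentials, by $\beta$ and $\beta'$, so that $s_+=1$ at a fixed point of $G_0$. The rotated divisors have the same zeroth entry and the same differences $\cA_k-\cA_0$, so they agree. Comparing $\cA_0$ gives $\beta\equiv\beta'$ modulo $2\pi$. Hence $D=D'$, and the claim follows by compactness.

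\emph{Step 4: the solution.} Let $D$ be the divisor of $\varphi$, let $\zeta=\cA(D)$, and let $u_n$ be the solution whose initial divisor is the truncation of $D$. By \eqref{lin} and Step 3,
\[
D_n(\beta,x,t)\to\cA^{-1}\big(\zeta-\tfrac\beta{2\pi}\mathbf 1+x\nu+t\nu'\big).
\]
Use \eqref{trace} with $\beta=0$ and $\beta=-\pi/2$. It shows that $u_n$ converges boundedly and pointwise to a function $u=\mathcal M(\zeta+x\nu+t\nu')$ with $\mathcal M$ continuous. So $u$ solves the equation, and $u(\cdot,0)=\varphi$ by Step 1.
\end{proof}

\section{Almost Reducibility at the Critical Regularity}\label{sec:kam}

Let $\omega\in\DC(\kappa,\tau)$ and $\epsilon=\|\widetilde\varphi\|_{H^{2\tau}}$, and regard $Q$ as a function on $\bbT^d$. We first fix a large $K$ and then take $\epsilon$ small. Constants $C$ depend only on $d,\kappa,\tau$, while constants $C_K$ may also depend on $K$. Put
\[
N_j=K^j,\qquad L_j=2(2N_j)^\tau/\kappa .
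\]
The numbers $\langle k,\omega\rangle$ with $|k|\le N_j$ are $2/L_j$-separated.

A map $B:\bbT^d\to\mathrm{SU}(1,1)/\{\pm I\}$ \emph{conjugates} a system $U$ to $B^{-1}UB-B^{-1}\partial_\omega B$. Conjugacies $B_j$ are measured in the Hilbert--Schmidt norm, and other matrices in the operator norm.

\subsection{The iteration}

\begin{prop}\label{prop:kam}
For every $\lambda\in\bbR$ and $j\ge0$, the system $-i\lambda\sigma_3+Q$ is conjugated by some $B_j$ to $A_j+\widetilde F_j$, with $A_j\in\mathrm{su}(1,1)$ constant. Each index $j$ is assigned one of three types: \emph{diagonal}, in which case $A_j$ is diagonal; \emph{small}, in which case $|A_j|\le1/(2L_j)$; or \emph{hyperbolic}. The index $0$ is diagonal, and the following hold.
\begin{enumerate}
\item[(a)] $\|B_j\|_{L^8}^2\le\fb_j\le4K^{\tau j}$, where $\fb_{j+1}\le2K^\tau\fb_j$ if $j$ is small and $\fb_{j+1}=2\fb_j$ otherwise.
\item[(b)] $\|\widetilde F_j\|_{L^1}\le C_K\epsilon\,\fb_jL_j^{-2}$.
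\item[(c)] The rotation number of $A_j+\widetilde F_j$ is $\rho(\lambda)-\xi_{k_j}$. Here $k_0=0$, $|k_{j+1}-k_j|\le N_j$, and $k_{j+1}=k_j$ unless $j$ is diagonal.
\item[(d)] If $j$ is hyperbolic, then so are all later indices, $\lambda\notin\Sigma$, and $\rho(\lambda)=\xi_{k_j}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q=4/3$, and define
\[
\|F\|_{p,j}=\sum_{\alpha}\frac{N_{j-1}^{-|\alpha|}}{\alpha!}\|\partial^\alpha F\|_{L^p},\qquad [F]_{p,j}=\|F\|_{p,j}-\|F\|_{L^p}.
\]
These norms satisfy H\"older's inequality, and $[F]_{p,j+1}\le K^{-1}[F]_{p,j}$. By Bernstein's inequality, $\|F\|_{p,j+1}\le C\|F\|_{L^p}$ for trigonometric polynomials of degree at most $N_j$. Let $S_j$ be a smooth even Fourier cutoff that equals $1$ for $|k|\le N_j/2$ and $0$ for $|k|>N_j$. For every $m$,
\begin{equation}\label{tail}
\|(1-S_j)F\|_{q,j+1}\le C_mK^{-m}\|F\|_{q,j},
\end{equation}
with $C_m$ independent of $K$. For the terms with $|\alpha|\ge m$ this is immediate, and for the others it is Jackson's inequality.

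Let $Q_0=0$, and for $j\ge1$ let $Q_j$ be the part of $Q$ with $|k|\le N_{j-1}$. Put
\[
e_j=\sum_i2^{-|i-j|}N_i^{2\tau}\|Q_{i+1}-Q_i\|_{L^2}.
\]
Then $\frac12e_j\le e_{j+1}\le2e_j$ and $\sum e_j^2\le C_K\epsilon^2$.

We construct $B_j$ conjugating $-i\lambda\sigma_3+Q_j$ to $A_j+F_j$. We start from $B_0=I$, $F_0=0$, $\fb_0=2$. Besides (a), the induction hypotheses are
\begin{equation}\label{ind}
[B_j]_{8,j}\le2\sqrt{\fb_j},\qquad \delta_j:=L_j\|F_j\|_{q,j}\le C_K^*\,e_j\fb_j/L_j ,
\end{equation}
where $C_K^*$ is fixed in Step 3. In particular $\delta_j\le C_Ke_j$. For hyperbolic $j$, $A_j$ will lie within $\nu/10$ of a Hermitian element of $\mathrm{su}(1,1)$ of norm $\nu>0$.

\emph{Step 1: removing nonresonant modes.} Let $\cL Y=\partial_\omega Y-[A_j,Y]$, and split $S_jF_j=f^{\rm r}+f^{\rm nr}$ as follows.

If $j$ is small or hyperbolic, put $f^{\rm r}=\widehat F_j(0)$. On each remaining mode, $\cL^{-1}$ has norm at most $C/|\langle k,\omega\rangle|$.

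If $j$ is diagonal, write $A_j=-i\mu\sigma_3$. The divisors are $\langle k,\omega\rangle$ on the diagonal and $\langle k,\omega\rangle\pm2\mu$ off it. At most one $k_*$ with $|k_*|\le N_j$ satisfies $|\langle k_*,\omega\rangle+2\mu|<1/L_j$. Let $f^{\rm r}$ consist of the mean of the diagonal part and, if $k_*$ exists, the mode $k_*$ of the upper right entry together with its conjugate in the lower left entry.

In every case, the remaining divisors $\eta_k$ of each entry are $2/L_j$-separated and at least $1/L_j$ in modulus. Hence $\|1/\eta_k\|_{\ell^q}\le CL_j$. By the H\"older and Hausdorff--Young inequalities, the $\mathrm{su}(1,1)$-valued solution of $\cL Y=f^{\rm nr}$ satisfies
\begin{equation}\label{Y}
\|Y\|_{\infty,j+1}\le C\sum_k|\widehat Y(k)|\le CL_j\|F_j\|_{L^q}\le C\delta_j .
\end{equation}
Since $\cL$ is a derivation, $e^{-Y}\cL e^Y=\int_0^1e^{-tY}f^{\rm nr}e^{tY}dt$. So $e^Y$ conjugates $A_j+F_j$ to
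\[
A_j+f^{\rm r}+(1-S_j)F_j+F^\sharp,\qquad L_j\|F^\sharp\|_{q,j+1}\le C\delta_j^2 .
\]
If $k_*$ exists, we conjugate further by $D=e^{i\langle k_*,\theta\rangle\sigma_3/2}$ and put $k_{j+1}=k_j-k_*$. Otherwise put $D=I$ and $k_{j+1}=k_j$. This turns $A_j+f^{\rm r}$ into a constant
\[
A'=\begin{bmatrix}it&v\\ \overline v&-it\end{bmatrix},\qquad|A'|=|t|+|v| .
\]

\emph{Step 2: normalizing the constant.} We choose a constant $P\in\mathrm{SU}(1,1)$ and put $B_{j+1}=B_je^YDP$ and $A_{j+1}=P^{-1}A'P$. This gives (c).

Suppose that $j$ is diagonal. Then $|v|\le C\delta_j/L_j$. If $|t|\ge2|v|$, we diagonalize $A'$ with $|P|^2\le\sqrt3$, and $j+1$ is diagonal. Otherwise $|A'|\le3|v|\le1/(2L_{j+1})$, we take $P=I$, and $j+1$ is small.

If $j$ is hyperbolic, we take $P=I$, and $j+1$ is hyperbolic. In both of these cases $\|B_{j+1}\|_{L^8}^2\le2\fb_j=:\fb_{j+1}$.

Suppose that $j$ is small. There is a one-parameter group $P_b$, with $|P_b|^2=e^b$ for $b\ge0$, that multiplies $|t|+|v|$ by $e^{-b}$ and $|t|-|v|$ by $e^b$. Increase $b$ from $0$ until the norm is at most $1/(2L_{j+1})$, or $v=0$, or $t=0$. Accordingly, $j+1$ is small, diagonal, or hyperbolic with $\nu\ge1/(2L_{j+1})$. Since $A'=A_j+\widehat F_j(0)$,
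\begin{equation}\label{P}
|P|^2\le K^\tau\big(1+2L_j|\widehat F_j(0)|\big).
\end{equation}
In Step 4 we define $\fb_{j+1}$ for this case so that it is at least $|P|^2\fb_j$.

\emph{Step 3: propagation of \eqref{ind}.} Put $\mathfrak d_j=[B_j]_{8,j}/\sqrt{\fb_j}$. We have $\|e^YD\|_{\infty,j+1}\le2$ and $[e^YD]_{\infty,j+1}\le1$. Leibniz' rule gives
\begin{equation}\label{dB}
\mathfrak d_{j+1}\le2\mathfrak d_j/K+[e^YD]_{\infty,j+1}\le2 .
\end{equation}
The new error is
\begin{equation}\label{F}
F_{j+1}=(DP)^{-1}\big((1-S_j)F_j+F^\sharp\big)DP+B_{j+1}^{-1}(Q_{j+1}-Q_j)B_{j+1}.
\end{equation}
By \eqref{tail} and H\"older's inequality with $\frac34=\frac18+\frac12+\frac18$,
\[
\delta_{j+1}\le CK^{2\tau}(C_mK^{-m}+C\delta_j)\delta_j+C_Ke_{j+1}\fb_{j+1}/L_{j+1},
\]
where the last $C_K$ does not depend on $C_K^*$. Let $C_K^*$ be twice that constant. Fix $m>3\tau$, take $K$ large, and then take $\epsilon$ small. The first term is then at most $\frac14K^{-\tau}\delta_j$, and \eqref{ind} follows for $j+1$. Since $\widetilde F_j=F_j+B_j^{-1}(Q-Q_j)B_j$, we also obtain (b).

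\emph{Step 4: runs of small indices.} Let $j$ belong to a maximal run of consecutive small indices that starts at $i\ge1$. Put $g_j=e_j+2^{i-j}$. Within the run $D=I$, so \eqref{Y} and \eqref{dB} give $\mathfrak d_j\le C_Kg_j$. We claim that
\begin{equation}\label{dec}
L_jF_j=F'+N_j^{-1}\dv F'',\qquad\|F'\|_{L^q}\le C_Ke_jg_j,\quad\|F''\|_{L^q}\le C_Ke_j .
\end{equation}
For $j=i$, take $F''=0$. For $j>i$, use \eqref{F} at the index $j-1$. The term with $F^\sharp$ goes into $F'$. A function $f$ with Fourier support in $|k|\ge cN$ can be written as $N^{-1}\dv f''$ with $\|f''\|_{L^p}\le C(c)\|f\|_{L^p}$. We apply this to $(1-S_{j-1})F_{j-1}$ and to $Q_j-Q_{j-1}$. In the last term of \eqref{F}, we then move the divergence outside. The resulting terms contain $N_j^{-1}\nabla B_j$, so they gain the factor $\mathfrak d_j$ and go into $F'$. This proves \eqref{dec}.

In particular $L_j|\widehat F_j(0)|\le C_Ke_jg_j$. Moreover, $F_j\mapsto Y$ is a Fourier multiplier that obeys \eqref{Y}. So $Y=Y'+N_j^{-1}\dv Y''$, with $\|Y'\|_\infty\le C_Ke_jg_j$ and $\|Y''\|_\infty\le C_Ke_j$. Now
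\[
|B_je^Y|^8=|B_j|^8+\mathcal G(B_j)\cdot Y+O(|Y|^2|B_j|^8),
\]
where $\mathcal G$ is a homogeneous real polynomial of degree $8$. Integrating by parts,
\[
\Big|\int\mathcal G(B_j)\cdot Y\Big|\le C\fb_j^4\big(\|Y'\|_\infty+\mathfrak d_j\|Y''\|_\infty\big)\le C_Ke_jg_j\fb_j^4 .
\]
In view of \eqref{P}, we may take $\fb_{j+1}=K^\tau(1+C_Ke_jg_j)\fb_j$.

For small $\epsilon$, the product of the factors $1+C_Ke_jg_j$ over any $r$ runs is at most
\[
\exp\Big(C_K\sum e_j^2+2rC_K\sup e_j\Big)\le2^{r+1}.
\]
Each run is preceded by a diagonal index, at which $\fb_j$ grows only by the factor $2\le K^\tau/2$. Hence $\fb_{j+1}\le4K^{\tau(j+1)}$, which completes (a).

\emph{Step 5: hyperbolic indices.} Let $j$ be the first one. For $l\ge j$ we have $|A_{l+1}-A_l|\le\delta_l/L_l$. The total drift is at most $C_K\epsilon/L_j\le\nu/10$, as required. Since $\fb_{l+1}=2\fb_l$, \eqref{ind} shows that $\delta_l$ decays geometrically. So $B_l$ converges uniformly. Its limit conjugates $-i\lambda\sigma_3+Q$ to a constant hyperbolic matrix, first in the sense of distributions and then, by continuity, along every orbit. This proves (d).
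\end{proof}

\subsection{Gap estimates and homogeneity}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Adding a continuous $\mathrm{su}(1,1)$-valued perturbation to a system changes its rotation number by at most the $L^1$ norm of the perturbation. The Lyapunov exponent is at most the $L^1$ norm of the Hermitian part of the system.

\emph{Lyapunov exponent and H\"older continuity.} If no index is hyperbolic, then $\gamma(\lambda)\le C/L_j$ for all $j$, so $\gamma(\lambda)=0$. By (d), this applies to every $\lambda\in\Sigma$. For such $\lambda$, apply the same $B_j$ at another energy $\lambda'$. This gives
\[
|\rho(\lambda')-\rho(\lambda)|\le C/L_j+CL_j|\lambda'-\lambda| .
\]
Optimizing in $j$ gives H\"older continuity, since $\rho$ is constant on gaps.

\emph{Heights.} In each gap choose a point where $\gamma$ is maximal. At this point some index is hyperbolic. By (c) and (d) the gap is some $G_k$, and we call the point $\lambda_k$. Let $X_j$ be the set of labels $k$ for which $j$ is the last diagonal index at $\lambda_k$. For $k\in X_j$ we have $|k|\le2N_j$ and
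\begin{equation}\label{h}
h_k\le\|\widetilde F_j\|_{L^1}\le C_K\epsilon\,\fb_jL_j^{-2}\le C_K\epsilon(1+|k|)^{-\tau}.
\end{equation}
The points $\xi_k$ with $|k|\le2N_j$ are $2^{-\tau}/L_j$-separated.

Next we show that $\fb_j$ is rarely large. Let $\mathcal E_l$ be the closed $1/L_l$-neighborhood of $\{\xi_{k'}:|k'|\le2N_{l-1}\}$. If the index $l$ is small at $\lambda_k$, then $\xi_k\in\mathcal E_l$ by (b) and (c). Hence, by (a), for $i\le j$,
\[
\fb_j\le C_KL_i\,2^{j-i}\Pi_i(\xi_k),\qquad\Pi_i=\prod_{i<l<j}(1+K^\tau1_{\mathcal E_l}).
\]
Let $W_i$ be the supremum, over intervals $J$ of length $1/L_i$, of the sum of $\Pi_i(\xi_k)$ over $k\in X_j$ with $\xi_k\in J$. Then $W_j\le C$. Such an interval $J$ is covered by at most $2K^\tau$ intervals of length $1/L_{i+1}$, and at most $C$ of these meet $\mathcal E_{i+1}$. So $W_i\le CK^\tau W_{i+1}$. Together with \eqref{h}, this gives
\begin{equation}\label{count}
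\sum_{k\in X_j,\ \xi_k\in J}h_k\le C_K\epsilon\,C_0^{j-i}/L_j\qquad(|J|\le1/L_i,\ i\le j),
\end{equation}
with $C_0$ independent of $K$. We take $K$ so large that $C_0\le K^\eta$, where $\eta=\frac1{10}$ if $\tau=1$ and $\eta=\frac12(\tau-1)$ otherwise.

If $1/L_{i+1}<|J|\le1/L_i$, then at most one label in $\bigcup_{j<i}X_j$ has $\xi_k\in J$. Sum \eqref{count} over $j\ge i$, and subdivide longer intervals. We find that for every interval $J$, with at most one label omitted,
\begin{equation}\label{carl}
\sum_{\xi_k\in J}h_k\le C_K\epsilon|J| .
\end{equation}

\emph{Homogeneity.} Let $z=\lambda+ir$ with $\lambda\in\Sigma$, and write $\Theta(z)=\xi+iy$. We estimate the harmonic measure of the gaps in $\bbC_+$, seen from $z$. Put $J=[\xi-10y,\xi+10y]$.

The function $\frac2\pi(\pi-\arg(\Theta-\xi-10y))$ is positive and harmonic, and it is at least $1$ on every gap with $\xi_k$ to the right of $J$. So these gaps have harmonic measure at most $\frac2\pi\arctan\frac1{10}$. The same bound holds on the left.

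The function $h_k\Im(\xi_k-\Theta)^{-1}$ is at least $1$ on $G_k$, so $G_k$ has harmonic measure at most $h_k/y$. By \eqref{carl}, the gaps with $\xi_k\in J$ contribute at most $20C_K\epsilon$, apart from one. That one does not contain $\lambda$, so it contributes at most $\frac12$.

Thus $\Sigma$ has harmonic measure at least $\frac14$. The complement of $(\lambda-6r,\lambda+6r)$ has harmonic measure less than $\frac18$. Hence $|\Sigma\cap(\lambda-6r,\lambda+6r)|\ge\pi r/8$.

\emph{Summability.} From here on, constants may also depend on $K$, $\omega$ and $\varphi$. Write $N=N_j$. By \eqref{count} with $i=0$, for $T\ge1$,
\[
\sum_{k\in X_j,\ |\xi_k|\le T}h_k\le CTN^{\eta-\tau}.
\]
If $\tau>1$, take $T=CN$ and sum over $j$.

If $\tau=1$, then $d=2$. Take $T=N^{4/5}$; it remains to treat the labels with $|\xi_k|>T$. We use the trace formula for the fourth moment. For smooth $\widetilde\varphi$, the Riccati equation
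\begin{equation}\label{ric}
\partial_xs_+=-2izs_++i\varphi+i\overline\varphi s_+^2
\end{equation}
gives the asymptotic expansion of $\Theta(iy)$. Its coefficients are the conserved quantities of \eqref{nls}, and they are also the moments of $\gamma(\lambda)\,d\lambda/\pi$. The fourth moment is the mean of a differential polynomial of order two that is controlled by $\|\widetilde\varphi\|_{H^2}$. By approximation and lower semicontinuity, $\int(1+\lambda^4)\gamma(\lambda)\,d\lambda<\infty$ for our $\varphi$.

There are at most $CN^2$ labels in $X_j$. Their points $\lambda_k$ satisfy $|\lambda_k-\xi_k|\le C$, and they are $cN^{-2}$-separated by H\"older continuity. Take $y=N^{-5/2}$ and use $h_k\le\gamma(\lambda_k+iy)=y+(P_y*\gamma)(\lambda_k)$. Summed over the labels with $|\xi_k|>T$, the kernels $P_y(\lambda_k-t)$ give at most $C/y$ for all $t$, and at most $CN^2y$ for $|t|\le T/2$. Therefore
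\[
\sum_{k\in X_j,\ |\xi_k|>T}h_k\le CN^2y+Cy^{-1}T^{-4}\le CN^{-1/2},
\]
which is summable in $j$.

Finally, $|\lambda_k|h_k$ is bounded by \eqref{h}, so
\begin{equation}\label{mom}
\int|\lambda|\gamma(\lambda)\,d\lambda\le C\sum_k(1+|\lambda_k|)h_k^2<\infty .
\end{equation}
Absolute continuity now follows from Proposition~\ref{prop:inv}.
\end{proof}

\section{Embedding the Critical Almost Mathieu Operator}\label{sec:emb}

Let $v_0(x)=2\mathbf K^2\operatorname{sn}^2(2\mathbf Kx)$, where $\operatorname{sn}$ has modulus $1/\sqrt2$ and quarter period $\mathbf K$. This function is nonnegative and $1$-periodic. It vanishes only at the integers, where it has nondegenerate minima. The Lam\'e potential $v=n(n+1)v_0$ has exactly $n$ bounded gaps \cite{Ince}. In this section $c$ and $C$ are absolute constants.

\begin{prop}\label{prop:emb}
There is $c_0>0$ such that the following holds for all large $n$. Suppose that $\alpha\in\bbR$ satisfies $|e^{im\alpha}-1|\ge\Gamma^{-1}e^{-|m|/2}$ for all $m\ne0$, where $1\le\Gamma\le e^{c_0n}$. Then there is a function $W(x,\vartheta)$ with these properties.
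\begin{enumerate}
\item[(a)] It is holomorphic for $|\Im x|<1/(4n)$, $|\Im\vartheta|<1$, real for real arguments, and $2\pi$-periodic in $\vartheta$. It satisfies $W(x+1,\vartheta)=W(x,\vartheta+\alpha)$ and $|W-v|\le e^{-c_0n}$.
\item[(b)] The spectrum of $-\partial_x^2+W(\cdot,0)$ consists of a Cantor set of measure zero and, to its right, finitely many intervals, one of them a half-line. The Lyapunov exponent vanishes on the spectrum.
\end{enumerate}
\end{prop}

\subsection{The lowest band}
Let $\Delta(E)$ be the discriminant of $-y''+vy=Ey$, and let $E_0$ be its smallest zero. Let $y_1$ and $y_0$ be the solutions with $y_1(1)=y_0(0)=1$ and $y_1(0)=y_0(1)=0$. Put
\[
\Phi(E,x)=\begin{bmatrix}y_1&y_0\\y_1'&y_0'\end{bmatrix},\qquad A(\zeta)=\begin{bmatrix}\zeta&-1\\1&0\end{bmatrix}.
\]
Every solution satisfies $y(x+1)+y(x-1)=\Delta y(x)$. Hence $\Phi(E,x+1)=\Phi(E,x)A(\Delta(E))$.

\begin{lemma}\label{lem:band}
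Let $\ell=|\Delta'(E_0)|$. For large $n$ we have $\ell\ge e^{cn}$. For complex $E$ and $x$ with $|E-E_0|\le10$ and $\operatorname{dist}(x,[0,1])<1/n$, the matrix $\Phi$ is holomorphic and
\[
\Delta(E)=-\ell(E-E_0)(1+o(1)),\qquad|\Phi|+|\Phi\sigma_3\Phi^{-1}|\le n^C,\qquad|\Phi^{-1}|\le n^C\ell .
\]
\end{lemma}

\begin{proof}
By the harmonic approximation \cite{Si}, the first band lies at $c_1n+o(n)$ for some $c_1>0$. The bottom of the second band and the first Dirichlet eigenvalue on $[0,1]$ lie at $3c_1n+o(n)$. So the Dirichlet resolvent is bounded on the disk.

Since $|v-E|\le Cn^2$, solutions and their derivatives are comparable, up to powers of $n$, on intervals of length $O(1/n)$, including complex ones. Hence $y_0$, $y_1$ and the Dirichlet Green function $Sy_1(x)y_0(x')$, $x\le x'$, are bounded by $n^C$, together with their first derivatives in each variable. Here $S=1/y_1'(0)=-1/\det\Phi$. The entries of $\Phi\sigma_3\Phi^{-1}$ are sums of such products at $x=x'$, so they are bounded by $n^C$.

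The zeros of $S$ are the Dirichlet eigenvalues. These, and the zeros of $\Delta$ other than $E_0$, are at distance at least $cn$ from the disk, and the $j$th of them is at least $\pi^2j^2$. By Hadamard's factorization, $S$ and $\Delta/(E-E_0)$ have logarithmic derivatives $O(n^{-1/2})$ on the disk.

We have $\Delta=S\,(y_1'(1)-y_0'(0))$, and the second factor has $E$-derivative $-\int_0^1(y_0^2+y_1^2)$. So $\ell$ and $|S|$ are comparable up to powers of $n$. Finally, $v-E_0\ge cn^2$ on $[\frac14,\frac34]$. At $E=E_0$, therefore, $y_0$, $y_1$ and their derivatives are $O(e^{-cn})$ at $x=\frac12$. Their Wronskian is $\mp1/S$, so $\ell\ge e^{cn}$.
\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Proposition~\ref{prop:emb}]
We measure the energy from $E_0$, and we choose $c_0$ so that $\ell\ge e^{3c_0n}$.

\emph{Step 1: the almost Mathieu cocycle at large energy.} Put $A_\vartheta(\zeta)=A(\zeta-2\cos\vartheta)$. For $|\zeta|\ge C\Gamma$ and $|\Im\vartheta|\le2$, the equations
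\[
p(\vartheta+\alpha)=\frac1{\zeta-2\cos\vartheta-p(\vartheta)},\qquad q(\vartheta)=\frac1{\zeta-2\cos\vartheta-q(\vartheta+\alpha)}
\]
have holomorphic solutions $p,q=\zeta^{-1}+O(\zeta^{-2})$, by contraction. The matrix $Z=\left[\begin{smallmatrix}1&q\\p&1\end{smallmatrix}\right]$ satisfies
\[
A_\vartheta Z(\vartheta)=Z(\vartheta+\alpha)\diag\big(1/p(\vartheta+\alpha),\,q(\vartheta)\big).
\]
Solve the cohomological equations for the logarithms of the two diagonal entries. On $|\Im\vartheta|\le1$ this gives a diagonal matrix $g=O(\Gamma/\zeta)$ such that
\[
A_\vartheta\,(Ze^g)(\vartheta)=(Ze^g)(\vartheta+\alpha)\diag(w,w^{-1}),\qquad w=w(\zeta)=\zeta+O(1/\zeta).
\]
The two constants are reciprocal because $\det A_\vartheta=1$. The estimate for $w$ uses that $\cos$ has mean zero. Put $\eta=w+w^{-1}$ and $\mathcal N=\left[\begin{smallmatrix}1&1/w\\1/w&1\end{smallmatrix}\right](Ze^g)^{-1}$. Then
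\begin{equation}\label{N}
\mathcal N(\zeta,\vartheta+\alpha)A_\vartheta(\zeta)=A(\eta(\zeta))\,\mathcal N(\zeta,\vartheta).
\end{equation}
The diagonal entries of $\mathcal N-I$ are $O(\Gamma/\zeta)$, and the other two are $O(\Gamma/\zeta^2)$.

On the annulus $\frac14<|E|<8$, define $h$ by $\Delta(h(E))=\eta(\Delta(E))$, so that $h(E)=E+O(\ell^{-2})$. Put
\[
J(E,x,\vartheta)=\Phi(h(E),x)\,\mathcal N(\Delta(E),\vartheta)\,\Phi(E,x)^{-1}.
\]
By Lemma~\ref{lem:band}, $|J-I|+|h(E)-E|\le\sigma:=n^C\Gamma/\ell$.

\emph{Step 2: a factorization.} We seek $X_0$, holomorphic in $|E|<3$, and $X_\infty$, holomorphic in $|E|>2$ with $X_\infty(\infty)=I$, such that $X_0=\mathcal TX_\infty$, where $\mathcal TX=(X\circ h)J$.

Let $P_+$ and $P_-$ be the projections onto the nonnegative and the negative powers of $E$. We compute them by Cauchy integrals over $|E|=4$ and $|E|=1$ respectively. The system
\[
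X_0=I+P_+(\mathcal T-1)X_\infty,\qquad X_\infty=I+P_-(\mathcal T^{-1}-1)X_0
\]
is a contraction of norm $O(\sigma)$ in $H^\infty(|E|<3)\times H^\infty(|E|>2)$. Its solution is $I+O(\sigma)$ and is holomorphic in $x$ and $\vartheta$. By moving the contours, $X_0$ extends to $|E|<7$ and $X_\infty$ extends to $|E|>\frac12$.

The defect $Y=\mathcal TX_\infty-X_0$ satisfies $P_+Y=0$, and $Y^\flat=\mathcal T^{-1}Y$ satisfies $P_-Y^\flat=0$. Hence
\[
Y=P_-(\mathcal T-1)Y^\flat,\qquad Y^\flat=P_+(\mathcal T^{-1}-1)Y,
\]
and the same contraction estimate gives $Y=0$.

Repeat this argument with $J=1$ and with $E$ in place of $I$. It gives functions $f_0$ and $f_\infty=E+O(1/E)$, both within $O(\sigma)$ of the identity, with $f_0=f_\infty\circ h$. They are univalent on $|E|\le3$ and $|E|\ge2$, they commute with complex conjugation, and their images cover $\bbC$. We use $\widetilde E=f_0(E)$, respectively $\widetilde E=f_\infty(E)$, as a new spectral parameter. Any two holomorphic functions on the two pieces that are matched by $h$ define an entire function of $\widetilde E$. By Liouville's theorem, $(X_0,X_\infty)$ is therefore unique. In particular it is real for real arguments.

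\emph{Step 3: the potential.} On the annulus,
\[
(X_0\Phi)(E,x,\vartheta)=(X_\infty\Phi)(h(E),x,\vartheta)\,\mathcal N(\Delta(E),\vartheta),
\]
and $\mathcal N$ does not depend on $x$. So the matrices $\partial_x(X\Phi)(X\Phi)^{-1}$, for $X=X_0$ and $X=X_\infty$, define an entire function $U$ of $\widetilde E$. Write $X_\infty=I+(r_{ij})/E+O(E^{-2})$. Expanding at infinity and using Liouville's theorem,
\[
U=\begin{bmatrix}-r_{12}&1\\v-\widetilde E+r_{11}-r_{22}&r_{12}\end{bmatrix}.
\]
The system $\psi'=U\psi$ is equivalent to $-\psi_1''+W\psi_1=\widetilde E\psi_1$, where
\[
W=v+r_{11}-r_{22}-\partial_xr_{12}+r_{12}^2=v+O(n\sigma).
\]

For $|x|<1/n$, \eqref{N} gives
\[
J(E,x+1,\vartheta)=J(E,x,\vartheta+\alpha)\,\Xi,\qquad\Xi=\Phi(E,x)A_\vartheta(\Delta)A(\Delta)^{-1}\Phi(E,x)^{-1}.
\]
The matrix $\Xi$ is holomorphic in the whole disk. By uniqueness,
\begin{equation}\label{cov}
X_\infty(E,x+1,\vartheta)=X_\infty(E,x,\vartheta+\alpha),\qquad X_0(E,x+1,\vartheta)=X_0(E,x,\vartheta+\alpha)\,\Xi .
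\end{equation}
So $W(x+1,\vartheta)=W(x,\vartheta+\alpha)$ near $x=0$. This identity extends $W$ to the strip and proves (a).

\emph{Step 4: the spectrum.} By \eqref{cov}, the transfer matrix of $U$ from $x=0$ to $x=1$, viewed as a cocycle over $\vartheta\mapsto\vartheta+\alpha$, is conjugate to a known one. At $\widetilde E=f_\infty(E)$ it is conjugate to the constant monodromy matrix of $v$ at energy $E$. At $\widetilde E=f_0(E)$ it is conjugate to $A_\vartheta(\Delta(E))$, the critical almost Mathieu cocycle.

The spectrum is the set of energies without uniform hyperbolicity \cite{Jo}. For irrational $\alpha/2\pi$, the critical almost Mathieu operator has a Cantor spectrum of measure zero \cite{La,AK}, on which its Lyapunov exponent vanishes \cite{BJ}. This proves (b).
\end{proof}

\section{An Obstruction to Almost Periodicity}\label{sec:obs}

Let $V:\bbT^d\to\bbR$ be real analytic. Assume that $-\partial_x^2+V(\omega x)$ has the properties in Proposition~\ref{prop:emb}(b), with spectrum $\Sigma_V$ and Cantor part $\sfK$. Let $a_0^2>\|V\|_\infty$. Suppose that for each $a\in[a_0,2a_0]$ we are given a positive real analytic solution of Miura's equation
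\begin{equation}\label{miura}
\partial_\omega\widetilde\varphi_a+\widetilde\varphi_a^2=a^2+V .
\end{equation}

\begin{prop}\label{prop:obs}
The set $\mathcal S$ of those $a\in[a_0,2a_0]$ for which the datum $\varphi_a$ has an almost periodic solution is at most countable.
\end{prop}

If $\psi$ solves \eqref{sys} with potential $\varphi_a$, then $y=\psi_1+i\psi_2$ solves $-y''+Vy=(z^2-a^2)y$. For $z\ne0$ this is a conjugacy between the two systems. At $z=0$, \eqref{sys} is uniformly hyperbolic because $\widetilde\varphi_a>0$. Hence
\[
\Sigma=\{\lambda:\lambda^2-a^2\in\Sigma_V\},\qquad\gamma=0\text{ on }\Sigma .
\]
Let $I$ be the image of $(\min\sfK,\max\sfK)$ under $E\mapsto\sqrt{E+a^2}$. Enumerate the gaps of $\sfK$, and let $G_1,G_2,\dots\subset I$ be the corresponding gaps of $\Sigma$.

\subsection{Time frequencies}
Let $a\in\mathcal S$, and let $u$ be the almost periodic solution. By Lemma~\ref{lem:uniq}, $u$ is smooth, its derivatives are bounded on bounded time intervals, and $u(x,-t)=\overline{u(x,t)}$. Equation \eqref{nls} is the compatibility condition of \eqref{sys} with
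\[
\psi_t=\begin{bmatrix}-2iz^2-i|u|^2&2izu-u_x\\-2iz\overline u-\overline u_x&2iz^2+i|u|^2\end{bmatrix}\psi .
\]
This evolution preserves $\Sigma$, $\gamma$ and the Weyl solutions. Let $\psi(z;x,t)$ be the joint solution that decays as $x\to+\infty$.

Let $\mathcal H$ be the uniform closure of $\{e^{i\beta}u(\cdot+x,t)\}$. It is compact, and all its elements have spectrum $\Sigma$. For $z$ in a neighborhood of $\bbC_+\cup(\bbR\setminus\Sigma)$, $s_+$ is analytic in $z$ and continuous on $\mathcal H$. So $s_+(z;x,t)=\psi_1/\psi_2$ is almost periodic in $(x,t)$. By Bohr's theorem, for $\lambda$ in a gap $G$,
\begin{equation}\label{freq}
\arg s_+(\lambda;0,t)=-2\Omega_Gt+\text{(an almost periodic function)}.
\end{equation}
By continuity, $\Omega_G$ does not depend on $\lambda\in G$.

\begin{lemma}\label{lem:rel}
If $a\in\mathcal S$, then there are integers $n_1,\dots,n_m$, not all zero, with $\sum n_i=0$ and $\sum n_i\Omega_{G_i}=0$.
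\end{lemma}

\begin{proof}
Suppose not, and fix $m$ and points $\lambda_i\in G_i$, $i\le m$. Apply Lemma~\ref{lem:dense} to the differences of the arguments \eqref{freq}. It shows that $(e^{i\beta}s_+(\lambda_i;0,t))_{i\le m}$ has dense range in the torus. So some element of $\mathcal H$ has $s_+(\lambda_i)=1$ for all $i\le m$. Its function $R$ is positive on $G_i$ to the right of $\lambda_i$.

Let $m\to\infty$, and let each $\lambda_i$ tend to the left endpoint of $G_i$. We obtain an element of $\mathcal H$ with $R>0$ on every $G_i$. Since $\sfK$ has measure zero, $\arg R(\lambda+i0)=0$ almost everywhere on $I$. By the exponential Herglotz representation, $\log R$ continues analytically across $I$, with real values. Then $m_++m_-=-2/R$ is analytic and real on $I$. So neither half-line operator has spectrum in $I$, and the whole-line operator has no essential spectrum there. But $\Sigma\cap I$ is nonempty and has no isolated points, a contradiction.
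\end{proof}

\begin{lemma}\label{lem:martin}
Let $a\in\mathcal S$ and $\sfF_a=(-\infty,-a^2]\cup\Sigma_V$. There is a continuous function $M_a$ on $\bbC$ that vanishes on $\sfF_a$, is positive and harmonic elsewhere, and satisfies $M_a(E)=2|\Im E|+o(1)$ at infinity. Its Riesz measure $\mu_a$ gives mass $(\Omega_{G_j}-\Omega_{G_i})/\pi$ to the part of $\sfK$ between the $i$th and $j$th gaps, whenever $G_i$ lies to the left of $G_j$.
\end{lemma}

\begin{proof}
We have $\partial_x\log\psi_2=iz-i\overline us_+$. By \eqref{ric}, $\partial_t\log\psi_2+\partial_x(\overline us_+)$ is a polynomial in $z,u,\overline u,s_+$. Denote its mean over $\bbR^2$ by $i\Theta_1(z)$. This function is analytic in $\bbC_+$ and across the gaps. Averaging over long intervals in $x$ shows that $t^{-1}\log\psi_2(z;0,t)\to i\Theta_1(z)$. On a gap $G$, $\psi_1$ is a constant multiple of $\overline{\psi_2}$, so $\Re\Theta_1=\Omega_G$ there.

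For $z=\lambda+iy\in\bbC_+$, let $\phi=-\frac12\log(|\psi_2|^2-|\psi_1|^2)$. It differs from $-\log|\psi_2|$ by a bounded function of $(x,t)$. The two Lax equations give
\[
\phi_x=y\,\frac{1+|s_+|^2}{1-|s_+|^2},\qquad\phi_t=4\lambda\phi_x-\frac{4y\Re(u\overline{s_+})}{1-|s_+|^2}.
\]
Taking means, $\gamma_1=\Im\Theta_1$ satisfies
\[
|\gamma_1-4\lambda\gamma|\le2\|u\|_\infty\gamma .
\]
So $\gamma_1$ tends to zero on $\Sigma$, and $\gamma_1=2\Im z^2+O(|z|)$. The substitution $(z,u)\mapsto(-\overline z,\overline u)$ sends $s_+$ to $-\overline{s_+}$. Since $u(x,-t)=\overline{u(x,t)}$, it follows that $\gamma_1(-\overline z)=-\gamma_1(z)$. The set $\Sigma$ contains all large real $\lambda$, so reflection and the Laurent expansion give $\gamma_1=2\Im z^2+O(|z|^{-2})$.

Put $M_a(E)=\gamma_1(\sqrt{E+a^2})$ for $E\in\bbC_+$, and extend it by $M_a(\overline E)=M_a(E)$. It vanishes on $\sfF_a$. It is harmonic across the gaps because $\Re\Theta_1$ is constant there, and it is positive by the maximum principle. The formula for $\mu_a$ follows from the Cauchy--Riemann equations.
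\end{proof}

\subsection{Varying the Miura parameter}

\begin{proof}[Proof of Proposition~\ref{prop:obs}]
By Lemmas~\ref{lem:rel} and \ref{lem:martin}, each $a\in\mathcal S$ satisfies $\int_\sfK f\,d\mu_a=0$ for some nonzero, locally constant $f:\sfK\to\bbZ$. There are countably many such $f$. So it suffices to fix $f$ and show that every $a$ in the zero set is isolated from the left in that set.

Let $a'<a$ be points of $\mathcal S$, and let $\sigma$ be the restriction of $\mu_{a'}$ to $(-a^2,-a'^2]$. It is a nonzero positive measure. The domain $\bbC\setminus\sfF_a$ is regular, since $M_a$ is a barrier. The function $M_a-M_{a'}$ vanishes on $\sfF_a$ and at infinity, and its Laplacian in this domain is $-2\pi\sigma$. So it is the Green potential of $\sigma$. Consequently, on $\sfK$, the measure $\mu_a-\mu_{a'}$ is the balayage of $\sigma$ onto $\sfF_a$. This means that
\begin{equation}\label{bal}
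\int_\sfK f\,d\mu_a-\int_\sfK f\,d\mu_{a'}=\int w\,d\sigma ,
\end{equation}
where $w$ is the bounded solution of the Dirichlet problem in $\bbC\setminus\sfF_a$ with boundary values $f$ on $\sfK$ and $0$ elsewhere. The function $w$ does not depend on $a'$.

By reflection, $w$ is real analytic in $\sqrt{E+a^2}$ near $E=-a^2$. It cannot vanish on a real interval to the right of $-a^2$. Indeed, its normal derivative vanishes there by symmetry, so $w$, and hence $f$, would be identically zero. Thus $w$ has a constant nonzero sign just to the right of $-a^2$. Therefore \eqref{bal} is nonzero for all $a'<a$ sufficiently close to $a$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:yes}]
Since $2\tau\ge2d-2>d/2$, the datum is continuous. By Theorem~\ref{thm:spec} and \eqref{mom}, Proposition~\ref{prop:inv} gives an almost periodic solution $u$ of the stated form. By Lemma~\ref{lem:uniq}(a), $u(x,t)=\widetilde u(\omega x,t)$ with $\widetilde u\in C(\bbR,H^{2\tau})$. Since $2\tau-1>(d-1)/2$, the trace theorem on line segments shows that $u$ satisfies \eqref{class}. Uniqueness follows from Lemma~\ref{lem:uniq}(b).
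\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
By Dirichlet's theorem, \eqref{liminf} holds for every $s<2d-2$. So we may assume $s>d/2$. Let $\omega\in\DC(\kappa,\tau)$. Constants may now depend on $\omega$ and $s$.

Take $k$ from a sequence that realizes \eqref{liminf}, with its sign chosen so that $\langle k,\omega\rangle=2\pi\delta>0$. Put $N=|k|$. Choose a coordinate vector $e_l$ not parallel to $k$, and put $\alpha=\omega_l/\delta$. Then $|\alpha|\le CN^\tau$. If $m\ne0$ and $j$ is the integer nearest to $m\alpha/2\pi$, then
\[
|m\alpha-2\pi j|=\delta^{-1}|\langle me_l-jk,\omega\rangle|\ge N^{-C}|m|^{-\tau}.
\]
So Proposition~\ref{prop:emb} applies with $\Gamma=N^C$ and $n=\lceil C'\log N\rceil$, where $C'$ is large. Define
\[
V(\theta)=\delta^2\,W\Big(\frac{\langle k,\theta\rangle}{2\pi},\ \theta_l-\alpha\frac{\langle k,\theta\rangle}{2\pi}\Big).
\]
By part (a) of that proposition, $V$ is a real analytic function on $\bbT^d$, and $V(\omega x)=\delta^2W(\delta x,0)$. So it has the spectral properties assumed in Section~\ref{sec:obs}. By Cauchy's estimates, for $C'$ large,
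\[
\|V\|_{H^s}\le C\delta^2\big(n^2N^s+N^Ce^{-c_0n}\big)\le C\big(\delta N^{s/2}\log N\big)^2 .
\]
This tends to zero along the sequence.

Fix a small $a_0>0$, and then choose $k$ so that $\|V\|_{H^s}\le ca_0^2$ with $c$ small. Writing $\widetilde\varphi_a=a+p$, equation \eqref{miura} becomes
\[
p=(\partial_\omega+2a)^{-1}(V-p^2).
\]
The inverse is convolution along the flow with $e^{-2ax}1_{x>0}$, so it has norm at most $1/(2a)$ in every translation invariant norm. The equation is therefore solved by contraction, both in the algebra $H^s$ and in the bounded holomorphic functions on a thin complex neighborhood of $\bbT^d$. For all $a\in[a_0,2a_0]$ this gives a positive real analytic $\widetilde\varphi_a$ with $\|\widetilde\varphi_a\|_{H^s}\le Ca_0$. By Proposition~\ref{prop:obs}, all but countably many of these data have no almost periodic solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
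Condition \eqref{liminf} holds for every $s<2\tau(\omega)$. With Theorems~\ref{thm:yes} and \ref{thm:no}, this gives (a) and (b). By the Khintchine--Groshev theorem, almost every $\omega$ has $\tau(\omega)=d-1$ and satisfies
\[
|\langle k,\omega\rangle|<\frac{|k|^{1-d}}{\log|k|\,\log\log|k|}
\]
for infinitely many $k$. For such $\omega$, \eqref{liminf} also holds at $s=2d-2$. This gives (c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, Ann. of Math. 164 (2006).
\bibitem{BLY1} R. Bessonov, M. Luki\'c, P. Yuditskii, Reflectionless canonical systems, I. Arov gauge and right limits, Integral Equations Operator Theory 94 (2022).
\bibitem{BLY2} R. Bessonov, M. Luki\'c, P. Yuditskii, Reflectionless canonical systems, II. Almost periodicity and character-automorphic Fourier transforms, arXiv:2011.05266.
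\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein, M. Luki\'c, Almost periodicity in time of solutions of the KdV equation, Duke Math. J. 167 (2018).
\bibitem{BJ} J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002).
\bibitem{Cai} A. Cai, The absolutely continuous spectrum of finitely differentiable quasi-periodic Schr\"odinger operators, arXiv:2103.15525.
\bibitem{CCYZ} A. Cai, C. Chavaudret, J. You, Q. Zhou, Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles, arXiv:1706.08649.
\bibitem{CW} A. Cai, X. Wang, Polynomial decay of the gap length for $C^k$ quasi-periodic Schr\"odinger operators and spectral application, J. Funct. Anal. 281 (2021).
\bibitem{CKV} A. Chapouto, R. Killip, M. Vi\c{s}an, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, Duke Math. J. 173 (2024).
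\bibitem{Ch} C. Chavaudret, Almost reducibility for finitely differentiable $\mathrm{SL}(2,\bbR)$-valued quasi-periodic cocycles, arXiv:1011.1765.
\bibitem{CG} S. Clark, F. Gesztesy, Weyl--Titchmarsh $M$-function asymptotics, local uniqueness results, trace formulas, and Borg-type theorems for Dirac operators, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{DG} D. Damanik, M. Goldstein, On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data, J. Amer. Math. Soc. 29 (2016).
\bibitem{DLVY} D. Damanik, M. Luki\'c, A. Volberg, P. Yuditskii, The Deift conjecture: a program to construct a counterexample, preprint (2021).
\bibitem{DJ} C. De Concini, R. Johnson, The algebraic-geometric AKNS potentials, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{Deift} P. Deift, Some open problems in random matrix theory and the theory of integrable systems, Contemp. Math. 458 (2008); II, SIGMA 13 (2017).
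\bibitem{EVY} B. Eichinger, T. VandenBoom, P. Yuditskii, KdV hierarchy via Abelian coverings and operator identities, Trans. Amer. Math. Soc. Ser. B 6 (2019).
\bibitem{El} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).
\bibitem{FLLZ} J. Fillman, L. Li, M. Luki\'c, Q. Zhou, Almost periodic solutions of the cubic defocusing nonlinear Schr\"odinger equation, arXiv:2508.01132.
\bibitem{GH} F. Gesztesy, H. Holden, Soliton Equations and Their Algebro-Geometric Solutions, Vol. I, Cambridge University Press, 2003.
\bibitem{He} M. Herman, Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol. 2, Ast\'erisque 144 (1986).
\bibitem{Ince} E. L. Ince, Further investigations into the periodic Lam\'e functions, Proc. Roy. Soc. Edinburgh 60 (1940).
\bibitem{Jo} R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, J. Differential Equations 61 (1986).
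\bibitem{JM} R. Johnson, J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).
\bibitem{KO} Y. Katznelson, D. Ornstein, The absolute continuity of the conjugation of certain diffeomorphisms of the circle, Ergodic Theory Dynam. Systems 9 (1989).
\bibitem{Klaus} F. Klaus, Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\bbR)$, arXiv:2609.29147.
\bibitem{Ko} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in Stochastic Analysis, North-Holland, 1984.
\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu, S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.
\bibitem{La} Y. Last, Zero measure spectrum for the almost Mathieu operator, Comm. Math. Phys. 164 (1994).
\bibitem{PR} A. Poltoratski, C. Remling, Reflectionless Herglotz functions and Jacobi matrices, Comm. Math. Phys. 288 (2009).
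\bibitem{Rem} C. Remling, The absolutely continuous spectrum of Jacobi matrices, Ann. of Math. 174 (2011).
\bibitem{Ru} H. R\"ussmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, Lecture Notes in Phys. 38 (1975).
\bibitem{SSB} C. Sadel, H. Schulz-Baldes, Random Dirac operators with time reversal symmetry, Comm. Math. Phys. 295 (2010).
\bibitem{Si} B. Simon, Semiclassical analysis of low lying eigenvalues, I, Ann. Inst. H. Poincar\'e Sect. A 38 (1983).
\bibitem{SY95} M. Sodin, P. Yuditskii, Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum, Comment. Math. Helv. 70 (1995).
\bibitem{SY97} M. Sodin, P. Yuditskii, Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions, J. Geom. Anal. 7 (1997).
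\bibitem{VY} A. Volberg, P. Yuditskii, Kotani--Last problem and Hardy spaces on surfaces of Widom type, Invent. Math. 197 (2014).
\bibitem{YZ} J. You, Q. Zhou, Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications, Comm. Math. Phys. 323 (2013).
\bibitem{Z1} S. Zhang, Space-time almost periodicity for the defocusing NLS hierarchy via local Toeplitz operators, arXiv:2611.29931.
\bibitem{Z2} S. Zhang, Failure of time almost periodicity for KdV and the defocusing cubic NLS with smooth limit-periodic initial data, arXiv:2612.10534.
\end{thebibliography}

\end{document}
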